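\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}
\makeatletter\let\c@equation\c@thm\makeatother
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\avg}{avg}

\title[The volume growth threshold for virtual abelianness]{Nonnegative Ricci curvature and the sharp volume growth threshold for virtual abelianness}
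\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Navarro, Pan and Zhu proved that an open manifold with nonnegative Ricci curvature and linear volume growth has a virtually abelian fundamental group. We find the exact growth order at which Heisenberg subgroups first appear. Let $n\ge25$ and $V_n=\frac12\big(n-4-\sqrt{(n-4)(n-12)}\big)>2$. If an open $n$-manifold with $\Ric\ge0$ has volume growth order less than $V_n$, then every finitely generated subgroup of its fundamental group is virtually abelian. This fails at order exactly $V_n$. For $n\le24$, the conclusion holds below order $2.24$. The proof combines the entropy of the heat kernel with a blow-down of successive covering spaces in the logarithm of the scale.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the work of Cheeger--Gromoll \cite{CG}, a closed manifold with $\Ric\ge0$ has a virtually abelian fundamental group. Wei \cite{Wei} showed that this is false for open (complete and noncompact) manifolds, where every finitely generated torsion-free nilpotent group occurs. One may ask how much volume an open manifold needs in order to carry such a group.

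\begin{defn}
The \emph{volume growth order} of an open manifold $M$ is
$$\ord(M)=\limsup_{r\to\infty}\frac{\log\vol B_r(p)}{\log r}.$$
\end{defn}

Navarro--Pan--Zhu \cite[Theorem A]{NPZ} proved that $\pi_1(M)$ is virtually abelian if $\Ric\ge0$ and the volume growth is linear. They asked whether $\ord(M)<2$ suffices \cite[Question 1.4]{NPZ}. In the linear case, Huang--Huang \cite{HH} strengthened the conclusion to a splitting of the universal cover. In \cite{NPZa}, virtual abelianness was obtained from sublinear diameter growth together with a relative volume condition which implies $\vol B_r(p)=o(r^2)$.

In this paper we determine the optimal growth order in every dimension $n\ge25$, with no other geometric assumption. It lies strictly above $2$. For $n\ge13$, set
$$V_n=\frac{n-4-\sqrt{(n-4)(n-12)}}{2},$$
the smaller root of $V=2+V^2/(n-4)$.

\begin{mainthm}\label{A}
Let $M^n$ be an open manifold with $\Ric\ge0$. Suppose that
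$$\ord(M)<\begin{cases}V_n&\text{if }n\ge25,\\ 56/25&\text{if }n\le24.\end{cases}$$
Then $\pi_1(M)$ has a nilpotent subgroup of index at most $C(n)$ whose commutator subgroup is a torsion group. In particular, every finitely generated subgroup of $\pi_1(M)$ is virtually $\Z^k$ with $k\le n-1$.
\end{mainthm}

\begin{mainthm}\label{B}
For every $n\ge13$, there is an open $n$-manifold $M$ with $\Ric>0$ and $\ord(M)=V_n$ whose fundamental group is the integral Heisenberg group.
\end{mainthm}

\begin{rems}
(1) The numbers $V_n=2+4/n+O(n^{-2})$ decrease to $2$, and $V_{25}=2.238\ldots$. Thus $\ord(M)\le2$ suffices in all dimensions, and no larger bound does.

(2) The hypotheses of \cite[Theorem A]{NPZ} and \cite[Theorem A]{NPZa} imply finite generation by Sormani's theorem \cite{Sor}, so Theorem \ref{A} contains both results. We do not claim finite generation under our weaker hypothesis. The whole group $\pi_1(M)$ in Theorem \ref{A} is virtually abelian whenever it is finitely generated or torsion-free.

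(3) Theorem \ref{A} cannot come from a splitting theorem. There are manifolds with $\Ric>0$, quadratic volume growth and $\pi_1=\Z$, going back to Nabonnand; see \cite[Remark 1.5]{NPZ}.
\end{rems}

Our results leave the exact threshold open in low dimensions.

\begin{quest}
Does Theorem \ref{A} hold with the bound $V_n$ when $13\le n\le24$?
\end{quest}

We now describe the proof. In a warped product over a ray whose $n$ directions grow like $r^{\lambda_i}$, one has $\ord(M)=\sum\lambda_i$, and the radial Ricci curvature gives $\sum\lambda_i^2\le\sum\lambda_i$. The radial exponent is $1$. A Heisenberg group forces two exponents to be at most $0$ and, because its center is quadratically distorted, a third to be at most $-1$. Applying Cauchy--Schwarz to the other $n-4$ exponents gives $\ord(M)\ge V_n$. The use of distortion goes back to Pan \cite{Pan}. Under sublinear diameter growth, a computation of this type on an asymptotic cone gave the dimension bound $n\ge12$ in \cite{NPZb}.

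On a general manifold we replace the exponents by the tensor $A=-2t\Hess\log H_t$, where $H_t$ is the heat kernel. Ni's entropy formula \cite{Ni} says that $|A|^2\le\tr A$ on average. We replace the directions by projections obtained from heat kernel pull-back metrics, as in \cite{AHPT}. Our Projection Theorem \ref{proj} expresses the growth of volumes and of orbit counts through $A$ and these projections. Related heat kernel quantities were recently applied to Gromov's volume growth conjecture \cite{Ge}.

One difficulty has no counterpart in the model. Large powers of a central element might become short because new loops appear at large scales, with no direction being contracted. To control this, we follow the scales, called \emph{widths}, at which the directions of a family of twisted products collapse. They behave like the successive minima in the parametric geometry of numbers \cite{SS}. Either two particular widths eventually stay apart, and the model bound holds, or they cross at arbitrarily large scales, which forces $\ord(M)\ge56/25$.

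\smallskip
\noindent\textbf{Organization of the paper.} Section \ref{s2} collects known results. Section \ref{s3} states the Projection Theorem and derives Theorem \ref{A} from it. The Projection Theorem is proved in Section \ref{s4}, and Theorem \ref{B} in Appendix \ref{app}.

\section{Preliminaries}\label{s2}

Constants $C$ depend only on $n$. Tensors carry the Hilbert--Schmidt inner product, $I$ is the identity, and $x_+=\max(x,0)$.

\subsection{Heat kernel and entropy}
On a complete manifold of dimension at most $n+1$ with $\Ric\ge0$, the heat kernel $H=H(x,z,t)$ satisfies the following, where $d=d(x,z)$ \cite{LY,Dav,SZ}:
\begin{equation}\label{gauss}
\begin{gathered}
H+\sqrt t\,|\nabla H|+t|\partial_tH|+t^2|\partial_t^2H|\le\frac{Ce^{-d^2/5t}}{\vol B_{\sqrt t}(x)},\\
H\ge\frac{e^{-d^2/3t}}{C\vol B_{\sqrt t}(x)},\qquad \sqrt t\,|\nabla\log H|\le C\Big(1+\frac d{\sqrt t}\Big).
\end{gathered}
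\end{equation}
On $(M^n,p)$ we use the logarithmic time $\tau$, with $t=e^{2\tau}$, and set
$$f=-\log H(p,\cdot,t),\qquad \mu_\tau=e^{-f}\vol,\qquad A_\tau=2t\Hess f,\qquad S(\tau)=\int f\,d\mu_\tau.$$

\begin{lem}[\cite{Ni}]\label{entropy}
We have $S(\tau)=\log\vol B_{e^\tau}(p)+O(1)$, $S'(\tau)=\int\tr A_\tau\,d\mu_\tau\in[0,n]$, and
$$\int_{\tau_1}^{\tau_2}\!\int|A_\tau|^2\,d\mu_\tau\,d\tau\le S(\tau_2)-S(\tau_1)+\frac n2 .$$
\end{lem}

\begin{proof}
The first claim follows from \eqref{gauss}. Next, $S'=2t\int|\nabla f|^2d\mu_\tau=\int\tr A_\tau\,d\mu_\tau$, and $\tr A_\tau\le n$ by the Li--Yau inequality. Bochner's formula gives $(\partial_t-\Delta)(|\nabla f|^2H)\le-2|\Hess f|^2H$. Integrating against cutoff functions with bounded Laplacian \cite{CC96} and using \eqref{gauss}, we get $S''\le2S'-2\int|A_\tau|^2d\mu_\tau$.
\end{proof}

\subsection{Ricci limit spaces}\label{limits}
The pointed measured Gromov--Hausdorff limits of the manifolds above, with normalized measures, form a compact space. In each limit, almost every point has a unique tangent cone, and this cone is Euclidean. A limit isometric to $\R^d$ carries a multiple of Lebesgue measure \cite{CC97}. We use three facts about a convergent sequence.

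(i) Heat kernels converge locally uniformly for positive times \cite[Theorem 3.3]{AHT}, and strongly in $W^{1,2}$ \cite[Theorem 2.19]{AHPT}. By \eqref{gauss}, their time derivatives also converge locally uniformly.

(ii) Uniformly bounded functions on balls of radius $2$, with uniformly bounded gradients and Laplacians, subconverge strongly in $W^{1,2}$ on the unit balls \cite[Theorem 4.4]{AH18}.

(iii) Under strong $W^{1,2}$ convergence, inner products of gradients converge strongly in $L^1$ \cite{AH17}. If they are bounded, they therefore converge strongly in every $L^r_{\rm loc}$, $r<\infty$.

\subsection{Covering spaces}
If $M^n$ is open with $\Ric\ge0$, then $\pi_1(M)$ has a nilpotent subgroup of index at most $C(n)$, whether or not it is finitely generated \cite[Corollary 4]{KW}. Any subgroup $\Z^k$ has $k\le n-1$ \cite{And}. For a normal covering $(\widehat Y,\hat x)\to(Y,x)$ with $\Ric\ge0$ and group $\Lambda$, the Dirichlet domain argument of \cite{And} and volume comparison give
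\begin{equation}\label{count}
\log\#\{g\in\Lambda: d(\hat x,g\hat x)\le r\}=\log\frac{\vol B_r(\hat x)}{\vol B_r(x)}+O(1).
\end{equation}

\begin{defn}
A \emph{tower} over $M$ is a finite sequence of normal Riemannian coverings $X_l\to M$, $l=0,1,\dots$, each with a central deck transformation $c_l$. We require that $(X_0,c_0)=(M,\mathrm{id})$ and that, for $l\ge1$, the element $c_l$ has infinite order and the covering factors as
$$X_l\to X_l/\langle c_l\rangle\to X_{l-1}\to M.$$
\end{defn}

\begin{lem}\label{tower}
Suppose that $\Gamma=\pi_1(M)$ is nilpotent and $[\Gamma,\Gamma]$ is not a torsion group. Then there is a tower $X_0,\dots,X_3$ in which $c_3$ is the commutator of two deck transformations.
\end{lem}

\begin{proof}
Let $\Gamma=\Gamma_1\supseteq\Gamma_2\supseteq\cdots$ be the lower central series. Each $\Gamma_{i+1}/\Gamma_{i+2}$ is a quotient of $(\Gamma_i/\Gamma_{i+1})\otimes(\Gamma/\Gamma_2)$, so $\Gamma_2/\Gamma_3$ is not torsion. Hence some $[g,h]$ has infinite order modulo $\Gamma_3$. By bilinearity, $g$ and $h$ are linearly independent in $\Gamma/\Gamma_2$. Take $X_3=\widetilde M/\Gamma_3$, $X_2=\widetilde M/\Gamma_2$, $X_1=X_2/\langle g\rangle$, and $(c_3,c_2,c_1)=([g,h],g,h)$.
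\end{proof}

\section{Logarithmic blow-downs of a tower of coverings}\label{s3}

Here we deduce Theorem \ref{A} from the Projection Theorem, whose proof occupies Section \ref{s4}. Throughout, $M^n$ is open with $\Ric\ge0$, $V=\ord(M)$, and a tower over $M$ is fixed.

\subsection{Statement of the Projection Theorem}
For $x\in M$ with a lift $\tilde x\in X_l$, $0\le\sigma\le\tau$, and $y\in\R$, put
\begin{align*}
\nu^l(x;\sigma,y)&=\#\{i\in\Z:\ |i|\le e^y,\ d(\tilde x,c_l^i\tilde x)\le e^\sigma\},\\
u^l(\sigma,y,\tau)&=S(\tau)+\int_M\log\frac{\nu^l(x;\sigma,y)}{\vol B_{e^\sigma}(\tilde x)}\,d\mu_\tau(x).
\end{align*}
Since $c_l$ is central, the choice of lift does not matter.

\begin{thm}[Projection Theorem]\label{proj}
Along some sequence $L\to\infty$, the functions $L^{-1}u^l(L\sigma,Ly,L\tau)$ converge locally uniformly to $C$-Lipschitz functions $U^l$. These are nondecreasing and $1$-Lipschitz in $y$, and
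\begin{equation}\label{bdry}
U^l(\tau,y,\tau)=\lim\frac1L\log\frac{\nu^l(p;L\tau,Ly)\vol B_{e^{L\tau}}(p)}{\vol B_{e^{L\tau}}(\tilde p)}.
\end{equation}
For almost every $\tau>0$, there are a random symmetric $n\times n$ matrix $A$ and random orthogonal projections $P^l_{\sigma,y}$ of $\R^n$, for $0<\sigma<\tau$ and $y\in\R$, depending measurably on all parameters, such that:
\begin{enumerate}
\item $\int_0^T\E|A|^2d\tau\le\int_0^T\E\tr A\,d\tau\le VT$ for every $T>0$;
\item $P^l_{\sigma,y}\ge P^{l'}_{\sigma',y'}$ if $\sigma\le\sigma'$ and either $l'<l$, or $l'=l$ and $y-\sigma\le y'-\sigma'$;
\item the ranks of the projections are not random, and almost everywhere
$$\partial_\sigma U^l=-\tr P^l_{\sigma,y},\qquad\partial_\tau U^l=\E\ip A{P^l_{\sigma,y}}.$$
\end{enumerate}
\end{thm}

We drop the index $l$ when it is fixed. By (2), the projections
$$Q_y=\lim_{s\downarrow0}P_{\tau-s,\,y-s}$$
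exist and are nonincreasing in $y$. Except at the at most $n$ values of $y$ where $Q_y$ jumps, (2) also gives $P_{\sigma,y}=Q_y$ for $\sigma$ close to $\tau$. Differentiate $\delta^{-1}\int_0^\delta U(\tau-s,y,\tau)\,ds$ in $\tau$ and let $\delta\to0$. For almost every $y$, dominated convergence yields
\begin{equation}\label{top}
\frac d{d\tau}U(\tau,y,\tau)=\E\ip{A-I}{Q_y}\quad\text{for almost every }\tau.
\end{equation}
Fix a countable dense set $\mathcal Y\subset(0,\infty)$ of values $y$ for which \eqref{top} and the identities in (3) hold almost everywhere in the remaining variables, at every level.

For a nonzero random projection $B$ of nonrandom rank, write $\lambda(B)=\E\ip AB/\tr B$. Let $Q^0=Q^0_y$ for one $y\in\mathcal Y$. The Calabi--Yau estimate $\vol B_R(x)\ge C^{-1}(R/r)\vol B_r(x)$, $R\ge r$ \cite{Yau}, gives $\partial_\sigma U^0\le-1$. Also $U^0(\tau,y,\tau)=y$ by \eqref{bdry}. Hence, for almost every $\tau$,
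\begin{equation}\label{radial}
\tr Q^0\ge1,\qquad\lambda(Q^0)=1.
\end{equation}

\subsection{Exponents of short powers}
Fix $l\ge1$ and write $|c^i|=d(\tilde p,c^i\tilde p)$. After passing to a subsequence, the closed sets
$$\{(L^{-1}\log i,\ \tau):\ i\ge1,\ \tau\ge0,\ |c^i|\le e^{L\tau}\}$$
converge in the sense of Kuratowski. Let $E(\tau)\subseteq[0,\infty)$ be the slice of the limit at $\tau$. It is closed and contains $0$. Taking powers shows that
\begin{equation}\label{spread}
E(\tau)+[0,s]\subseteq E(\tau+s).
\end{equation}
If $c=[g,h]$, then $c^{i^2}=[g^i,h^i]$ has displacement $O(i)$, so
\begin{equation}\label{distort}
[0,2\tau]\subseteq E(\tau).
\end{equation}
A \emph{gap} is a component of $(0,\infty)\setminus E(\tau)$. For $y\ge0$, set
$$N(y,\tau)=U(\tau,y,\tau)-U(\tau,0,\tau)=\lim L^{-1}\log\nu(p;L\tau,Ly).$$
This function is $C$-Lipschitz and $N(y,0)=0$, so $N(y,\tau)\le C\tau$.

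\begin{lem}\label{gaps}
{\rm(1)} $N(y,\tau)$ is the Lebesgue measure of $E(\tau)\cap[0,y]$. The set $E(\tau)$ is bounded and has finitely many gaps.

{\rm(2)} If $y$ lies in a gap of $E(\tau)$ and $\sigma\le\tau$, then $U(\sigma,\cdot,\tau)$ is constant on a neighborhood of $[y-(\tau-\sigma),y]$.
\end{lem}

\begin{proof}
(1) The function $N(\cdot,\tau)$ is $1$-Lipschitz and constant on gaps, which gives the upper bound. For the lower bound, fix $s>0$. Choose $y_1<\dots<y_r$ in $E(\tau)\cap[0,y)$ so that the intervals $[y_a,y_a+s]$ cover this set. Put $y_{r+1}=y$ and $\theta_a=\min(s,y_{a+1}-y_a)$. Take integers $i_a=e^{L(y_a+o(1))}$ with $|c^{i_a}|\le e^{L(\tau+o(1))}$. For small $\delta>0$ and large $L$, the integers
$$i=\sum m_ai_a,\qquad 0\le m_a\le e^{L(\theta_a-\delta)},$$
are distinct and satisfy $i\le e^{Ly}$ and $|c^i|\le e^{L(\tau+s)}$. Thus $N(y,\tau+s)\ge\sum\theta_a\ge|E(\tau)\cap[0,y]|$, and we let $s\to0$.

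It follows that $|E(\tau)|\le C\tau$ and, by \eqref{spread}, that $|E(\tau)+[0,s]|\le|E(\tau)|+Cs$. So there are at most $C$ gaps, and $E(\tau)$ is bounded.

(2) The points $x$ with $d(p,x)\le Le^{L\tau}$ have $\mu_{L\tau}$-measure tending to $1$. If $x$ is such a point and $d(\tilde x,c^i\tilde x)\le e^{L\sigma}$, then $|c^{mi}|\le3Le^{L\tau}$ for $1\le m\le e^{L(\tau-\sigma)}$. Since $y\notin E(\tau)$, the numbers $L^{-1}\log|i|$ avoid a fixed neighborhood of $[y-(\tau-\sigma),y]$ for large $L$. Hence $\nu(x;L\sigma,L\,\cdot\,)$ is constant there. The other points $x$ are negligible because $\log\nu=O(L)$.
\end{proof}

Let $[0,j(\tau)]$ be the component of $0$ in $E(\tau)$. It is followed by a gap, which we call the \emph{first gap}. By Lemma \ref{gaps}(2) and Theorem \ref{proj}(2,3), the projection $P_{\sigma,\cdot}$ is constant near $[y-(\tau-\sigma),y]$ whenever $y$ lies in a gap. For such $y$, it follows that $P_{\sigma,y}$ is nonincreasing in $\sigma$, tends to $Q_y$ as $\sigma\uparrow\tau$, and depends only on the gap.

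\subsection{The edge direction and the widths}
Let $Q^+$ be the value of $Q_y$ on the first gap, and $Q^-$ its value for $y$ slightly below $j(\tau)$. The \emph{edge direction} is the projection $e=e_l=Q^--Q^+$. By Theorem \ref{proj}(2), the projections $Q^0,e_1,e_2,\dots$ are mutually orthogonal.

\begin{lem}\label{edge}
For almost every $\tau$, we have $\tr e=1$, $\lambda(e)\le0$, and
$$\partial_\tau N(y,\tau)=\E\ip{I-A}{Q^--Q_y}\qquad\text{for all }y\in\mathcal Y.$$
\end{lem}

\begin{proof}
Write $j=j(\tau)$ and choose $y_-\in\mathcal Y$ slightly below $j$. Then $N(y_-,\tau')=y_-$ for $\tau'\ge\tau$, so its derivative at $\tau$ is zero. Subtracting \eqref{top} for $y_-$ from \eqref{top} for $y$ gives the formula.

Now let $y$ lie in the first gap. By \eqref{spread}, $N(y,\tau+s)\ge N(y,\tau)+s$ for small $s>0$. Hence $\E\ip{I-A}e\ge1$, and it remains to show $\tr e\le1$. For small $\delta>0$ and $\tau-\delta<\sigma<\tau$, we have
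$$P_{\sigma,j-\delta}\ge Q_{j-\delta+\tau-\sigma}\ge Q^-,\qquad P_{\sigma,y}=Q^+.$$
For almost every such $\delta$, the nonnegative function $\sigma\mapsto U(\sigma,y,\tau)-U(\sigma,j-\delta,\tau)$ therefore has derivative at least $\tr e$ on $(\tau-\delta,\tau)$. Its value at $\sigma=\tau$ is $\delta$, so $\tr e\le1$.
\end{proof}

Let $y$ lie in a gap of $E(T)$, hence in a gap of $E(\tau)$ for all $\tau\le T$. For almost every such $\tau$, the function $U(\cdot,y,\tau)$ is convex with integer slopes in $[-n,0]$. By continuity, this holds for every $\tau\le T$. We define the \emph{widths} $w_i=w_i(y,\tau)$ by
\begin{equation}\label{widths}
U(\sigma,y,\tau)-U(\tau,y,\tau)=\sum_{i=1}^n(w_i-\sigma)_+,\qquad\tau\ge w_1\ge\dots\ge w_n\ge0,
\end{equation}
and put $w_{n+1}=0$. They are $C$-Lipschitz in $\tau$, because $w_1+\dots+w_i$ is the minimum over $\sigma\in[0,\tau]$ of $i\sigma$ plus the left side of \eqref{widths}. Almost everywhere,
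$$\tr P_{\sigma,y}=\#\{i:w_i>\sigma\},\qquad\tr Q_y=\#\{i:w_i=\tau\}.$$
Consequently, for every $\tau$, we have $w_1=\tau$, and each $w_i(\cdot,\tau)$ is constant on gaps and nonincreasing from one gap to the next. From now on, primes on $w_i$ and $N$ denote $\tau$-derivatives.

Let $y\in\mathcal Y$. At almost every $\tau$, widths that coincide have equal derivatives, widths equal to $\tau$ have derivative $1$, and widths equal to $0$ have derivative $0$. Differentiating \eqref{widths} and using \eqref{top}, we obtain
\begin{equation}\label{speed}
\sum_{\sigma<w_i<\tau}w_i'=\E\ip A{P_{\sigma,y}-Q_y}\quad\text{for almost every }(\sigma,\tau).
\end{equation}

\begin{prop}\label{cost}
The following holds for almost every $\tau$. Let $a\ge0$ and $y\in\mathcal Y\setminus E(\tau)$. Let $B_1,\dots,B_r$ be nonzero random projections of nonrandom rank, orthogonal to each other and to $Q^0$. Then
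$$\E|A-aI|^2\ge(1-a)^2+\sum_{b=1}^r\tr B_b\,\big(a-\lambda(B_b)\big)_+^2+\sum_{w_i<\tau}(w_i'-a)_+^2 .$$
\end{prop}

\begin{proof}
Let $A^+,A^-\ge0$ be the positive and negative parts of the compression of $A-aI$ to $\ker Q^0$. Then
$$|A-aI|^2\ge|Q^0(A-aI)Q^0|^2+|A^-|^2+|A^+|^2.$$
By \eqref{radial}, the first term has expectation at least $(1-a)^2$. Next, $|A^-|^2\ge\sum_b\ip{A^-}{B_b}^2/\tr B_b$ and $\ip{A^-}{B_b}\ge\ip{aI-A}{B_b}_+$. Jensen's inequality gives the first sum.

The jumps of $\sigma\mapsto P_{\sigma,y}$ are projections orthogonal to each other and to $Q^0$. The jump at a width $w_i\in(0,\tau)$ has rank equal to the multiplicity of $w_i$, and its value of $\lambda$ is $w_i'$ by \eqref{speed}. The same argument with $A^+$ gives the second sum.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
Pass to a cover of degree at most $C(n)$ with nilpotent fundamental group $\Gamma$. This does not change $V$. Suppose that $[\Gamma,\Gamma]$ is not torsion, and take the tower of Lemma \ref{tower}. With $m=\max(n,24)-4$, we shall prove
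\begin{equation}\label{goal}
V\ge\min(V_{m+4},\,56/25).
\end{equation}
Since $V_{25}<56/25<V_{24}$, this contradicts the hypothesis. The last assertion of Theorem \ref{A} then follows, because a finitely generated nilpotent group with torsion commutator subgroup is virtually abelian.

We work at level $3$, where $j(\tau)\ge2\tau$ by \eqref{distort}. Let $v_i(\tau)$ be the value of $w_i(\cdot,\tau)$ on the first gap. Let $q\ge1$ be the largest integer such that $v_q(\tau)=\tau$ for arbitrarily large $\tau$. Call $\tau$ \emph{full} if $v_q(\tau)=\tau$. There is $\tau_0>0$ such that
$$w_{q+1}(y,\tau)\le v_{q+1}(\tau)<\tau\qquad\text{for all }\tau\ge\tau_0\text{ and all }y\text{ in a gap of }E(\tau).$$

Call $(T,y)$ \emph{admissible} if $T\ge\tau_0$ is full and $y\in\mathcal Y$ lies in the first gap of $E(T)$. For such a pair and $\tau\in[\tau_0,T]$, write $N=N(y,\tau)$, $w_i=w_i(y,\tau)$, and
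$$D=\sum_{i\le q}(\tau-w_i),\qquad k=\#\{i\le q:w_i<\tau\},\qquad k_0=\#\{i\le q:v_i<\tau\}.$$
Then $N\ge2\tau$ and $D(T)=0$. Both $N(\tau_0)$ and $D(\tau_0)$ are $O(1)$. Here and below, $O(1)$ is independent of the admissible pair. By Lemma \ref{edge}, the projection $B=Q^--Q_y$ satisfies, almost everywhere,
\begin{equation}\label{general}
N'=\E\ip{I-A}B,\qquad\tr B=1+k-k_0.
\end{equation}

Call $\tau\in[\tau_0,T]$ a \emph{crossing time} of $(T,y)$ if $w_q(y,\tau)\le v_{q+1}(\tau)$. Suppose that $\tau$ is not one. Choose $y_0\le y$ in $\mathcal Y$ and in the first gap of $E(\tau)$, and let $v_{q+1}<\sigma<w_q$. Then $P_{\sigma,y}\le P_{\sigma,y_0}$, the former has rank at least $q$, and the latter has rank at most $q$. So they are equal. Applying \eqref{speed} to $y$ and $y_0$, and writing $B=e+(Q^+-Q_y)$, we find at almost every non-crossing time
\begin{equation}\label{nocross}
N'-D'=1-\lambda(e)+\sum_{i\le q,\ v_i<\tau}\big(w_i'(y_0,\tau)-1\big).
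\end{equation}
We will repeatedly use the inequality $x_+^2\ge2\gamma x-\gamma^2$, valid for $\gamma\ge0$.

\medskip
\noindent\textbf{Case 1.} \emph{The crossing times of all admissible pairs are bounded by some $\tau_1\ge\tau_0$.}

Put $a=V_{m+4}/m\le1/3$ and $\gamma=1+a$. Then
$$(a-\lambda)_+^2\ge\gamma^2+2\gamma(-1-\lambda),\qquad(x-a)_+^2\ge2\gamma(x-1)+\gamma(1-3a)\ge2\gamma(x-1).$$
Apply Proposition \ref{cost} to $y_0$ and the projections $e_1,e_2,e_3=e$. Since $\lambda(e_1),\lambda(e_2)\le0$, equation \eqref{nocross} gives
$$\E|A-aI|^2\ge(1-a)^2+2a^2+(1+a)^2+2\gamma(N'-D'-2)$$
almost everywhere on $[\tau_1,T]$. The integral of the last term is at least $-O(1)$. On the other hand, Theorem \ref{proj}(1) gives
$$\int_0^T\E|A-aI|^2d\tau\le\big((1-2a)V+na^2\big)T.$$
Letting $T\to\infty$ through full times, and using $n-4\le m$, we get
$$(1-2a)V\ge2-ma^2=(1-2a)V_{m+4}.$$
Thus $V\ge V_{m+4}$.

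\medskip
\noindent\textbf{Case 2.} \emph{There are admissible pairs with arbitrarily large crossing times.}

Put $\rho=\E|A|^2-1$. Then $\rho\ge0$ and $\int_0^\tau\rho\le(V-1)\tau$. Taking $\gamma=\frac25,\frac65,\frac45$ gives, respectively,
$$(-x)_+^2\ge\tfrac45(1-x)-\tfrac{24}{25},\qquad x_+^2\ge\tfrac{24}{25}-\tfrac{12}5(1-x),\qquad x_+^2\ge\tfrac{24}{25}-\tfrac85(1-x).$$
For any admissible pair, apply Proposition \ref{cost} with $a=0$ and the projection $B$. The first two inequalities and \eqref{general} give
\begin{equation}\label{est1}
\rho\ge\tfrac45N'-\tfrac{12}5D'-\tfrac{24}{25}(1-k_0)+(w_{q+1}')_+^2 .
\end{equation}
We claim that
\begin{equation}\label{est2}
\rho\ge\tfrac45N'-\tfrac{12}5D'
\end{equation}
at almost every time that is not full, and also at almost every non-crossing time with $w_q<\tau$. If $\tau$ is not full, then $k_0\ge1$ and \eqref{est1} applies. If $\tau$ is full and non-crossing, then \eqref{nocross} reads $1-\lambda(e)=N'-D'$. Proposition \ref{cost} with $e$ in place of $B$, and the first and third inequalities, give
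$$\rho\ge\tfrac45(N'-D')-\tfrac85D'+\tfrac{24}{25}(k-1).$$
Since $k\ge1$ when $w_q<\tau$, the claim follows.

Now fix an admissible pair $(T,y)$ with a large crossing time. Define:
\begin{itemize}
\item $s$, the supremum of its crossing times;
\item $T_1$, the first time in $[s,T]$ at which $w_q(y,T_1)=T_1$;
\item $t$, the supremum of the full times smaller than $s$.
\end{itemize}
As $s$ is large, $t>\tau_0$. Note that $D(T_1)=0$. We estimate $\int_{\tau_0}^{T_1}\rho$ in two ways.

First, use \eqref{est1} on $(\tau_0,t)$, and \eqref{est2} on $(t,s)$ and on $(s,T_1)$. Since $N(T_1)\ge2T_1$,
\begin{equation}\label{first}
(V-1)T_1\ge\tfrac85T_1-\tfrac{24}{25}t-O(1).
\end{equation}

Second, choose a full time $t_1\ge\tau_0$ with $t-1\le t_1<s$, and a crossing time $s_1\ge\max(t_1,s-1)$ of $(T,y)$. Choose $y_1,y_2\in\mathcal Y$ in the first gaps of $E(t_1)$ and $E(s_1)$, respectively. We use $x_+^2\ge2x-1$ on three intervals. On $[\tau_0,t_1]$, inequality \eqref{est1} for the admissible pair $(t_1,y_1)$ gives
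$$\int_{\tau_0}^{t_1}\rho\ge\tfrac{16}{25}t_1+2v_{q+1}(t_1)-t_1-O(1).$$
On $[t_1,s_1]$, Proposition \ref{cost} gives $\rho\ge(w_{q+1}'(y_2,\cdot))_+^2$. Since $w_{q+1}(y_2,t_1)\le v_{q+1}(t_1)$,
$$\int_{t_1}^{s_1}\rho\ge2v_{q+1}(s_1)-2v_{q+1}(t_1)-(s_1-t_1).$$
On $(s,T_1)$, it gives $\rho\ge(w_q'(y,\cdot))_+^2$. Since $w_q(y,s)\le w_q(y,s_1)+C\le v_{q+1}(s_1)+C$,
$$\int_s^{T_1}\rho\ge2T_1-2v_{q+1}(s_1)-(T_1-s)-O(1).$$
Adding the three estimates,
\begin{equation}\label{second}
(V-1)T_1\ge T_1+\tfrac{16}{25}t-O(1).
\end{equation}

Add $\frac32$ times \eqref{second} to \eqref{first}. The terms in $t$ cancel, leaving
$$\tfrac52(V-1)T_1\ge\tfrac{31}{10}T_1-O(1).$$
As $T_1\ge s$ can be arbitrarily large, $V\ge56/25$. This proves \eqref{goal}, and hence Theorem \ref{A}. \qed

\section{Proof of the Projection Theorem}\label{s4}

\subsection{Twisted products and the first variation of the heat kernel}
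Fix a level $(X,c)$ of the tower, with deck group $\Lambda$. For $\ell>0$, let
$$Y=Y_\ell=(X\times\R)/\langle(c,\ell)\rangle .$$
This complete manifold has $\Ric\ge0$ and a parallel unit field $\partial$ tangent to the factor $\R$. The unimodular group $(\Lambda\times\R)/\langle(c,\ell)\rangle$ acts freely and properly on $Y$ by isometries, with quotient $M$. We regard invariant functions on $Y$ as functions on $M$, and invariant tensors as tensors on $TM\oplus\R\partial$. Tensors on $TM$ are extended by zero. By unimodularity,
\begin{equation}\label{mtp}
\int_M\int_YF(x,z)\,dz\,dx=\int_M\int_YF(x,z)\,dx\,dz
\end{equation}
for every invariant kernel $F$ that is nonnegative or integrable. Volume comparison and \eqref{gauss} then give, for invariant $F\ge0$, $\sigma\le\tau$ and $R\ge1$,
\begin{equation}\label{local}
\int_{B_{Re^\tau}(p)}F\,d\mu_\tau\le C(n,R)\int_{B_{(R+1)e^\tau}(p)}\Big(\avg_{B^Y_{e^\sigma}(x)}F\Big)\,d\mu_\tau(x).
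\end{equation}

Put $s=\epsilon_0e^{2\sigma}$, where the small constant $\epsilon_0(n)$ is chosen in Lemma \ref{variation}. Write $H_x(u)=H^Y(x,\cdot,u)$ and
$$k(x)=H^Y(x,x,2s),\qquad\dot k(x)=(\partial_tH^Y)(x,x,2s),\qquad G=\frac{4s}k\int_Y\nabla H_x(s)\otimes\nabla H_x(s)\,dx .$$
Let $P$ be the $TM$-block of $G$. By \eqref{gauss}, $|G|$ and $s|\dot k|/k$ are at most $C$. Given $(\sigma,y)$, we always take $\ell=e^{\sigma-y}$, and we set $\varphi_{\sigma,y}=\sigma+\log k$. By \eqref{gauss}, \eqref{count} and volume comparison,
\begin{equation}\label{phi}
\varphi_{\sigma,y}(x)=\log\frac{\nu(x;\sigma,y)}{\vol B_{e^\sigma}(\tilde x)}+O(1),\qquad|\nabla\varphi_{\sigma,y}|\le Ce^{-\sigma},
\end{equation}
and $\varphi_{\sigma,y}$ grows at most logarithmically in $x$.

The heat kernel of $Y$ is the sum of the translates of the product kernel. In particular,
$$k(x)=\sum_{i\in\Z}H^X(\tilde x,c^i\tilde x,2s)\,(8\pi s)^{-1/2}e^{-i^2\ell^2/8s}.$$
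Differentiating the Gaussian factor shows that $-\ell\,\partial_\ell\log k=1-G(\partial,\partial)\ge0$. Therefore
\begin{equation}\label{partials}
\partial_y\varphi=1-G(\partial,\partial)\in[0,1],\qquad\partial_\sigma\varphi=-\tr P+\big(\tr G+4s\dot k/k\big).
\end{equation}

For $0<u\le s$, abbreviate $\psi=H_x(u)$ and $\chi=H_x(2s-u)$. Define symmetric tensors at $z\in Y$ by
\begin{align*}
\kappa(x,z)&=\frac1{k(x)}\Big\{-H_x(s)^2I+2\int_0^s\Big[\nabla\chi\otimes\nabla\psi+\nabla\psi\otimes\nabla\chi-\big(\ip{\nabla\chi}{\nabla\psi}+\psi\Delta\chi\big)I\Big]du\Big\},\\
K(z)&=\int_Y\kappa(x,z)\,e^{f(z)-f(x)}\,dx,
\end{align*}
where $f$ is taken at time $t=e^{2\tau}$.

\begin{lem}\label{variation}
Let $\sigma\le\tau$. Then $|K|\le Ce^{d(p,\cdot)^2/100t}$, so $\int|K|^4d\mu_\tau\le C$. For almost every $\tau$,
$$\partial_\tau\int\varphi_{\sigma,y}\,d\mu_\tau=\int\ip{A_\tau}K\,d\mu_\tau .$$
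\end{lem}

\begin{proof}
Put $d=d(x,z)$ and $g_u=e^{-d^2/5u}/\vol B_{\sqrt u}(x)$. By \eqref{gauss},
$$|\kappa|\le Cg_s+C\int_0^s(us)^{-1/2}g_u\,du,\qquad f(z)-f(x)\le\frac{Cd}{\sqrt t}\Big(1+\frac{d+d(p,z)}{\sqrt t}\Big),$$
where $d(p,z)$ is measured in $M$. As $s\le\epsilon_0t$, the last expression is at most $C+d^2/10s+d(p,z)^2/100t$ when $\epsilon_0$ is small. This bounds $\int_Y|\kappa|e^{f(z)-f(x)}dx$, and hence $|K|$, as claimed.

Let $Z$ be a compactly supported vector field on $Y$, and put $J(u)=\int_Y\psi\,Z\chi$. Then $J(0+)=\frac12(Zk)(x)$ and $J(s)=-\frac12\int H_x(s)^2\dv Z$. Integrating by parts,
\begin{align*}
-J'(u)&=\int\big(\psi\,Z\Delta\chi-\Delta\psi\,Z\chi\big)\\
&=\int\Big[\ip{\nabla Z}{\nabla\chi\otimes\nabla\psi+\nabla\psi\otimes\nabla\chi}-\big(\ip{\nabla\chi}{\nabla\psi}+\psi\Delta\chi\big)\dv Z\Big].
\end{align*}
Hence $(Z\log k)(x)=\int_Y\ip{\nabla Z}{\kappa(x,\cdot)}$.

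The lift of $\nabla f$ grows at most linearly, and $\Hess f\in L^2(\mu_\tau)$ for almost every $\tau$. By the bounds above and \eqref{mtp}, a cutoff argument extends the formula to $Z=\nabla f$ for almost every $x$. Finally, $\partial_\tau\int\varphi\,d\mu_\tau=2t\int\ip{\nabla\varphi}{\nabla f}d\mu_\tau$, and \eqref{mtp} gives the result.
\end{proof}

\begin{lem}\label{variance}
For $\sigma\le\tau$, the variance of $\varphi=\varphi_{\sigma,y}$ with respect to $\mu_\tau$ is at most $C(1+\tau-\sigma)$.
\end{lem}

\begin{proof}
Lemmas \ref{entropy} and \ref{variation} hold, with the same constants, for any pole in place of $p$. They give $|e^{3u\Delta}\varphi-e^{u\Delta}\varphi|\le C$ on $M$ for $u\ge e^{2\sigma}$. Applying $e^{u\Delta}$ and \eqref{gauss}, we get
$$|\nabla(e^{4u\Delta}\varphi-e^{2u\Delta}\varphi)|\le Cu^{-1/2}.$$
Since $\varphi$ has logarithmic growth, $\nabla e^{u\Delta}\varphi\to0$ pointwise as $u\to\infty$. Summing over dyadic times, and using \eqref{phi} for small $u$, we obtain $|\nabla e^{u\Delta}\varphi|^2\le C/(u+e^{2\sigma})$. The lemma follows, since the variance equals $2\int_0^te^{(t-u)\Delta}\big(|\nabla e^{u\Delta}\varphi|^2\big)(p)\,du$.
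\end{proof}

\subsection{Euclidean scales}
For a pointed space $(W,x)$, let $\eta_W(x,\sigma)$ be the pointed Gromov--Hausdorff distance from $(e^{-\sigma}W,x)$ to the set of Euclidean spaces of dimension at most $n+1$, truncated at $1$. The next proof is in the spirit of Preiss's argument on tangent measures \cite{Pre}.

\begin{lem}\label{most}
As $\tau\to\infty$, we have $\frac1\tau\int_0^\tau\int\eta_{Y_\ell}(x,\sigma)\,d\mu_\tau(x)\,d\sigma\to0$ uniformly in $\ell$.
\end{lem}

\begin{proof}
Take sequences $\ell_i$ and $\tau_i\to\infty$. Choose $x$ according to $\mu_{\tau_i}$ and $\sigma$ uniformly in $[0,\tau_i]$. After passing to a subsequence, the laws of the normalized spaces $(e^{-\sigma}Y_{\ell_i},x)$ converge to a probability measure $\pi$ on the compact space of Section \ref{limits}. On that space, the functions
$$\Phi_b(W,x)=\avg_{B_1(x)}\eta_W(\cdot,-b)$$
are continuous, and they tend to $0$ pointwise as $b\to\infty$.

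Replacing $\sigma$ by $\sigma-b$ changes the average in the lemma by at most $b/\tau_i$. By \eqref{local} and \eqref{gauss}, its upper limit is therefore at most $C(n,R)\int\Phi_b\,d\pi+C/R$. Let $b\to\infty$ and then $R\to\infty$.
\end{proof}

\begin{lem}\label{errors}
Consider a sequence of data $(\ell,\sigma,\tau,z)$ with $\tau-\sigma\to\infty$, $d(p,z)=O(e^\tau)$ and $\eta_{Y_\ell}(z,\sigma)\to0$. Then the averages over $B^Y_{e^\sigma}(z)$ of
$$|\tr G+4s\dot k/k|^2\qquad\text{and}\qquad|K+I-G|^2$$
tend to $0$. So does the average of $|PP'-P'|^2$, if $P'$ belongs to data $(l',\ell',\sigma')$ with $\sigma'\ge\sigma$ and either $l'<l$, or $l'=l$ and $\ell'/\ell\to0$.
\end{lem}

\begin{proof}
Rescale so that $\sigma=0$, normalize the measure, and pass to a subsequence converging to $\R^d$. The weight $e^{f(z)-f(x)}$ tends to $1$ locally uniformly. In $\R^d$, the function $k$ is constant, and
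$$\int\nabla H_x(u)\otimes\nabla H_x(2s-u)\,dx=\frac k{4s}I,\qquad\int H_x(u)\Delta H_x(2s-u)\,dx=\dot k=-\frac{kd}{4s}.$$
Thus $G=I$ there. Write $K=K_0I+K_1$, where $K_1$ collects the terms $\nabla\chi\otimes\nabla\psi+\nabla\psi\otimes\nabla\chi$. In $\R^d$ we have $K_0=-1$ and $K_1=G$.

Each of $(\tr G+4s\dot k/k)^2$, $(K_0+1)^2$ and $|K_1-G|^2$ is an integral of products of scalar heat kernel quantities and inner products of gradients of heat kernels. By the bounds in Lemma \ref{variation}, small $u$ and distant $x$ contribute uniformly little. By (i) and (iii) of Section \ref{limits}, the averages of these three functions converge to their Euclidean values, which are zero. This proves the first assertion. Using (ii) as well, the same argument shows that
\begin{equation}\label{range}
\avg_{B_1(z)}|G\nabla h-\nabla h|^2\to0
\end{equation}
uniformly over functions $h$ with $|\nabla h|+|\Delta h|\le1$ on $B_2(z)$.

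Let $Y'$ be the twisted product that defines $P'$. There is a $1$-Lipschitz map $Y\to Y'$ over $M$ of the local form $(x,r)\mapsto(x,\theta r)$. If $l'=l$, take $\theta=\ell'/\ell$. If $l'<l$, take $\theta=0$, using $Y\to X_l/\langle c_l\rangle\to X_{l'}\to Y'$. Let $h$ be the pull-back of a heat kernel $H^{Y'}_x(s')$. Then $\nabla h$ is the $TM$-component of $\nabla H^{Y'}_x(s')$ plus $\theta$ times its $\partial$-component, and $\Delta h=(\Delta-(1-\theta^2)\partial^2)H^{Y'}_x(s')$.

Differentiating the Gaussian factor of the product kernel gives $s'|\partial^2H^{Y'}_x(s')|\le CH^{Y'}_x(2s')$. Since $\sigma'\ge0$, it follows that on $B_2(z)$
$$\sqrt{s'}\,(|\nabla h|+|\Delta h|)\le\frac{Ce^{-d(x,z')^2/Cs'}}{\vol B_{\sqrt{s'}}(z')},$$
where $z'$ is the image of $z$. Apply \eqref{range} to each such $h$ and integrate over $x\in Y'$. As $\theta\to0$, we get $GP'-P'\to0$ in mean square. Taking the $TM$-block finishes the proof.
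\end{proof}

\subsection{Passing to the limit}
\begin{proof}[Proof of Theorem \ref{proj}]
Put
$$U_L(\sigma,y,\tau)=\frac1L\Big(S(L\tau)+\int\varphi_{L\sigma,Ly}\,d\mu_{L\tau}\Big).$$
By \eqref{phi}, it differs from $L^{-1}u(L\sigma,Ly,L\tau)$ by $O(1/L)$. By \eqref{partials}, it is $C$-Lipschitz in $\sigma$, and nondecreasing and $1$-Lipschitz in $y$. By Lemmas \ref{entropy} and \ref{variation}, it is $C$-Lipschitz in $\tau$ up to an additive error $O(1/L)$. Also $U_L(0,0,0)\to0$. So a subsequence converges at every level, and \eqref{bdry} follows from \eqref{phi} and Lemma \ref{entropy}.

Evaluate the errors in Lemma \ref{errors} at $(L\sigma,Ly,L\tau)$. For the third error, take $(\sigma',y')$ with $\sigma'>\sigma$, and with $y'-\sigma'>y-\sigma$ if $l'=l$. Apply Lemma \ref{most} on each line $y-\sigma=\mathrm{const}$, along which $\ell$ is fixed. Together with Lemma \ref{errors}, \eqref{local} and the $L^4$ bound on $K$, this shows that all three errors tend to zero in $L^2(d\mu_{L\tau}\,d\sigma\,dy\,d\tau)$ on bounded parts of $\{0<\sigma<\tau\}$.

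Choose a measurable orthonormal frame of $TM$. For each level $l$ and each closed rational rectangle $R$ in the $(\sigma,y)$-plane, let $P^l_R(x)$ be the average over $R$ of the matrix $P$ at $(L\sigma,Ly)$. Push $d\mu_{L\tau}(x)\,d\tau$ forward by
$$(x,\tau)\mapsto\big(\tau,\ A_{L\tau}(x),\ (P^l_R(x))_{l,R}\big).$$
The matrices $P^l_R$ are bounded, and $A_{L\tau}$ is bounded in $L^2$ over bounded $\tau$-intervals. So a subsequence of these measures converges weakly, and expressions linear in $A$ pass to the limit. Disintegrating the limit in $\tau$ defines the random matrices $A$ and $P^l_R$. Lemma \ref{entropy} and lower semicontinuity give (1).

Consider rectangles contained in $\{0<\sigma<\tau\}$. Lemma \ref{variation} and the vanishing of the second error give, for almost every $\tau$,
$$\E\ip A{P_R}=\avg_R\partial_\tau U.$$
By \eqref{partials} and the vanishing of the first error, $\tr P_R(x)$ equals, up to $o(1)$ in mean square, minus the $\sigma$-difference quotient of $L^{-1}\varphi_{L\sigma,Ly}(x)$ across $R$, averaged in $y$. By Lemma \ref{variance}, this quotient has variance $O(1/L)$. Hence, almost surely,
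$$\tr P_R=-\avg_R\partial_\sigma U.$$
The vanishing of the third error gives $P^l_RP^{l'}_{R'}=P^{l'}_{R'}$ almost surely, whenever all points of $R$ and $R'$ satisfy the inequalities in (2) strictly.

Almost surely, the set function $R\mapsto|R|P^l_R$ is additive and has a bounded density $P^l_{\sigma,y}$. At Lebesgue points satisfying the same strict inequalities,
$$P^l_{\sigma,y}P^{l'}_{\sigma',y'}=P^{l'}_{\sigma',y'}.$$
In particular, the rank of $P^l_{\sigma,y}$ is monotone in the coordinates $(\sigma,y-\sigma)$, hence locally constant off a null set. Where it is locally constant, the last identity shows that $P^l_{\sigma,y}$ is the identity on its range, so it is an orthogonal projection. Taking the version that is right-continuous in these coordinates gives (2). The two formulas for $P_R$ give (3).
\end{proof}

\appendix
\section{Examples at the threshold}\label{app}

We use Wei's ansatz \cite{Wei}, as in the $13$-dimensional example of \cite{NPZb}, with logarithmic corrections that reach the endpoint.

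\begin{proof}[Proof of Theorem \ref{B}]
Let $m=n-4\ge9$ and $a=V_n/m\le1/3$, so that $ma(1-a)=2$. Put $b=12/(m(1-2a))$. For a large constant $L$, define
$$\rho=\tfrac12\log(1+r^2),\qquad\delta=\frac1{\rho+L},$$
$$f=r\,e^{-(1-a)\rho}(L\delta)^{-b},\qquad h_1=h_2=\delta,\qquad h_3=e^{-\rho}\delta^3.$$
Let $\mathrm{Nil}$ be the quotient of the real Heisenberg group by the integral one. Take invariant $1$-forms with $d\omega_1=d\omega_2=0$ and $d\omega_3=-\omega_1\wedge\omega_2$. Then
$$g=dr^2+f^2g_{S^m}+\sum_{i=1}^3h_i^2\omega_i^2$$
is a smooth complete metric on $M=\R^{m+1}\times\mathrm{Nil}$. Its volume density is $f^mh_1h_2h_3=r^{ma-1+o(1)}$, so $\ord(M)=V_n$.

Set $\alpha=a+b\delta$, $\beta_1=\beta_2=\delta$ and $\beta_3=1+3\delta$, and let a dot denote $d/d\rho$. Then
\begin{align*}
\frac{f'}f&=\frac{1+\alpha r^2}{r(1+r^2)},&-\frac{f''}f&=\frac{(1-\alpha)(3+\alpha r^2)-\dot\alpha r^2}{(1+r^2)^2},\\
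\frac{h_i'}{h_i}&=-\frac{\beta_ir}{1+r^2},&-\frac{h_i''}{h_i}&=\frac{\beta_i-(\beta_i+\beta_i^2-\dot\beta_i)r^2}{(1+r^2)^2}.
\end{align*}
The Ricci tensor is diagonal in the natural frame. For large $L$ we have $f''<0$, $0<f'<1$ and $h_i'<0$ on $r>0$. So the sphere directions have Ricci curvature
$$(m-1)\frac{1-f'^2}{f^2}-\frac{f''}f-\frac{f'}f\sum\frac{h_i'}{h_i}>0,$$
and its limit at $r=0$ is also positive.

Since $m\alpha(1-\alpha)=2+12\delta+O(\delta^2)$ and $\sum(\beta_i+\beta_i^2)=2+11\delta+O(\delta^2)$,
$$(1+r^2)^2\Ric(\partial_r,\partial_r)=3m(1-\alpha)+\sum\beta_i+\big(\delta+O(\delta^2)\big)r^2.$$
In the unit direction $E_i$ dual to $h_i\omega_i$, the Ricci curvature is $-\Delta\log h_i\mp h_3^2/(2h_1^2h_2^2)$, with the plus sign for $i=3$. Therefore
$$(1+r^2)^2\Ric(E_i,E_i)\ge\beta_i\Big(m+1+\big(V_n-2+O(\delta)\big)r^2\Big)-\tfrac12\delta^2(1+r^2).$$
Since $V_n>2$, $\beta_i\ge\delta$ and $\delta\le1/L$, both right-hand sides are positive when $L$ is large.
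\end{proof}

\begin{thebibliography}{99}
\bibitem{AH17} L. Ambrosio and S. Honda, New stability results for sequences of metric measure spaces with uniform Ricci bounds from below, in \emph{Measure Theory in Non-Smooth Spaces}, De Gruyter, 2017.
\bibitem{AH18} L. Ambrosio and S. Honda, Local spectral convergence in $RCD^*(K,N)$ spaces, arXiv:1703.04939.
\bibitem{AHPT} L. Ambrosio, S. Honda, J. Portegies and D. Tewodrose, Embedding of $RCD^*(K,N)$ spaces in $L^2$ via eigenfunctions, \emph{J. Funct. Anal.} 280 (2021).
\bibitem{AHT} L. Ambrosio, S. Honda and D. Tewodrose, Short-time behavior of the heat kernel and Weyl's law on $RCD^*(K,N)$ spaces, \emph{Ann. Global Anal. Geom.} 53 (2018).
\bibitem{And} M. Anderson, On the topology of complete manifolds of nonnegative Ricci curvature, \emph{Topology} 29 (1990).
\bibitem{CC96} J. Cheeger and T. Colding, Lower bounds on Ricci curvature and the almost rigidity of warped products, \emph{Ann. of Math.} 144 (1996).
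\bibitem{CC97} J. Cheeger and T. Colding, On the structure of spaces with Ricci curvature bounded below I, III, \emph{J. Differential Geom.} 46 (1997) and 54 (2000).
\bibitem{CG} J. Cheeger and D. Gromoll, The splitting theorem for manifolds of nonnegative Ricci curvature, \emph{J. Differential Geom.} 6 (1971).
\bibitem{Dav} E. B. Davies, Non-Gaussian aspects of heat kernel behaviour, \emph{J. London Math. Soc.} 55 (1997).
\bibitem{Ge} J. Ge, Heat kernel geometry and Gromov's volume growth conjecture, arXiv:2608.13553.
\bibitem{HH} H. Huang and X.-T. Huang, Splitting and slow volume growth for open manifolds with nonnegative Ricci curvature, arXiv:2510.22708.
\bibitem{KW} V. Kapovitch and B. Wilking, Structure of fundamental groups of manifolds with Ricci curvature bounded below, arXiv:1105.5955.
\bibitem{LY} P. Li and S.-T. Yau, On the parabolic kernel of the Schr\"odinger operator, \emph{Acta Math.} 156 (1986).
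\bibitem{NPZ} D. Navarro, J. Pan and X. Zhu, On the topology of manifolds with nonnegative Ricci curvature and linear volume growth, arXiv:2410.15488.
\bibitem{NPZa} D. Navarro, J. Pan and X. Zhu, Complete manifolds with nonnegative Ricci curvature and slow relative volume growth, arXiv:2604.14537.
\bibitem{NPZb} D. Navarro, J. Pan and X. Zhu, Nonnegative Ricci curvature and virtual abelianness in dimensions less than 12, arXiv:2606.27724.
\bibitem{Ni} L. Ni, The entropy formula for linear heat equation, \emph{J. Geom. Anal.} 14 (2004), and addenda, ibid.
\bibitem{Pan} J. Pan, Nonnegative Ricci curvature, nilpotency, and Hausdorff dimension, arXiv:2309.01147.
\bibitem{Pre} D. Preiss, Geometry of measures in $\R^n$: distribution, rectifiability, and densities, \emph{Ann. of Math.} 125 (1987).
\bibitem{SS} W. M. Schmidt and L. Summerer, Parametric geometry of numbers and applications, \emph{Acta Arith.} 140 (2009).
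\bibitem{Sor} C. Sormani, Nonnegative Ricci curvature, small linear diameter growth and finite generation of fundamental groups, \emph{J. Differential Geom.} 54 (2000).
\bibitem{SZ} P. Souplet and Q. S. Zhang, Sharp gradient estimate and Yau's Liouville theorem for the heat equation on noncompact manifolds, \emph{Bull. London Math. Soc.} 38 (2006).
\bibitem{Wei} G. Wei, Examples of complete manifolds of positive Ricci curvature with nilpotent isometry groups, \emph{Bull. Amer. Math. Soc.} 19 (1988).
\bibitem{Yau} S.-T. Yau, Some function-theoretic properties of complete Riemannian manifold and their applications to geometry, \emph{Indiana Univ. Math. J.} 25 (1976).
\end{thebibliography}

\end{document}
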